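\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ree}{\operatorname{Re}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ddd}[prop]{Definition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{kor}[prop]{Corollary}
\newtheorem{que}[prop]{Question}

\title{Proper actions of all the groups $Sp(n,1)$\\ on one uniformly convex space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(X,d)$ be the separable quaternionic hyperbolic space of infinite
dimension. The group $G=Sp(\infty,1)$ acts on $X$ by isometries and contains
all the Lie groups $Sp(n,1)$. For $n\ge 2$ these have property (T). Each of them
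acts properly by affine isometries on some uniformly convex Banach space, for
instance on $L^p$ with $p>4n+2$, but the known constructions do not control the
modulus of convexity as $n\to\infty$. We decide whether a given uniformly convex
space must carry only actions with fixed points once $n$ is large. The answer is
negative, and it is contained in the following theorem.

{\em Let $p>\pi/\arcsin(1/5)=15.60\dots$. There is a separable Banach space
$E$ which satisfies the Clarkson inequality of $L^p$, such that $G$ acts by
affine isometries on $E$ and on $E^*$ with orbits growing like
$d(o,go)^{1/p}$ and $d(o,go)^{1-1/p}$, respectively.}

In particular, all lattices in all the groups $Sp(n,1)$ act properly on one and
the same uniformly convex and uniformly smooth space. This space is a subspace
of a complex interpolation space between a space of bounded functions and a
Hilbert space.
\end{abstract}

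\tableofcontents

\section{Statement of the result}

\subsection{Introduction and statement of the main theorem}\label{intro}

For $n\in\N\cup\{\infty\}$ let $\HH^n$ be the left quaternionic Hilbert space of
square summable rows $x=(x_1,x_2,\dots)$ of length $n$. Its inner product is
$xy^*=\sum_i x_i\bar y_i$. By $Sp(n,1)$ we denote the group of bounded invertible
$\HH$-linear maps of $\HH\oplus\HH^n$ which preserve the form
$((a,x),(b,y))\mapsto a\bar b-xy^*$. We identify a point $x$ of the open unit ball
$X_n\subset\HH^n$ with the line through $(1,x)$. Then $Sp(n,1)$ acts
transitively on $X_n$ and preserves the distance given by
\begin{equation}\label{dist}
\cosh d(x,y)=\frac{|1-xy^*|}{\sqrt{(1-|x|^2)(1-|y|^2)}}\ .
\end{equation}
This is the quaternionic hyperbolic space of dimension $n$. We put
$X:=X_\infty$ and $G:=Sp(\infty,1)$, and we let $o\in X$ be the origin. For
every $n$ there are compatible inclusions $X_n\subset X$ and $Sp(n,1)\subset G$.

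Let $E$ be a Banach space. Following \cite{BFGM}, a topological group has
property $(F_E)$ if each of its continuous actions on $E$ by affine isometries
has a fixed point. An action of a locally compact group on $E$ is called
{\em proper} if $\|g\cdot 0\|\to\infty$ as $g$ leaves every compact set.

For $2\le n<\infty$ the group $Sp(n,1)$ has $(F_E)$ if $E$ is a Hilbert space, by
the theorems of Kostant and Delorme (see \cite{BHV}). On the other hand it acts
properly on an $L^p$-space if $p>4n+2$ (\cite{pansu}, \cite{CTV}). The moduli of
convexity of these $L^p$-spaces degenerate as $n\to\infty$. For other families of
Kazhdan groups depending on a parameter it is a theorem that such a degeneration
cannot be avoided, at least within large classes of Banach spaces (see
Subsection \ref{related}). This leads to the following problem, which to our
knowledge was undecided.

\begin{que}\label{question}
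Let $E$ be a uniformly convex Banach space. Does $Sp(n,1)$ have property $(F_E)$
for all sufficiently large $n$?
\end{que}

In order to give a quantitative answer we need two notions. Banach spaces are
complex, and $q$ always denotes the exponent conjugate to $p$.

\begin{ddd}
Let $p\in[2,\infty)$. A Banach space $E$ satisfies the {\em Clarkson inequality}
$(C_p)$ if for all $f,h\in E$
$$\left(\|f+h\|^p+\|f-h\|^p\right)^{1/p}\le 2^{1/p}\left(\|f\|^q+\|h\|^q\right)^{1/q}\ .$$
\end{ddd}

This is the inequality which Clarkson proved for $L^p$ and $L^q$. For unit
vectors it gives $\|\frac{f+h}2\|^p\le 1-\|\frac{f-h}2\|^p$, so that $E$ is
uniformly convex. It passes to subspaces and to the dual space
(Lemma \ref{clarkson}). Hence $E$ is also uniformly smooth.

\begin{ddd}[Pisier \cite{pisier79}, \cite{pisier10}]
Let $\theta\in(0,1)$. A Banach space is {\em strictly $\theta$-Hilbertian} if it
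is a complex interpolation space $[B,\cH]_\theta$, where $B$ is a Banach space
and $\cH$ is a Hilbert space.
\end{ddd}

We write $A\asymp A'$ if $C^{-1}A'\le A\le CA'$ with a constant $C$ which depends
only on $p$. Set
$$p_0:=\frac{\pi}{\arcsin(1/5)}=15.60\dots\ .$$

\begin{theorem}\label{main}
Let $p\in(p_0,\infty)$. There is a separable Banach space $E$ with the following
properties.
\begin{enumerate}
\item $E$ is a closed subspace of a strictly $\frac2p$-Hilbertian space. Both $E$
and $E^*$ satisfy $(C_p)$.
\item $G$ acts by affine isometries on $E$ and on $E^*$, and there are
$G$-equivariant maps $\Psi:X\to E$ and $\Psi^*:X\to E^*$ which vanish at $o$ and
satisfy
\begin{eqnarray*}
\|\Psi(x)-\Psi(y)\|&\asymp&\min\left(d(x,y),\ d(x,y)^{1/p}\right)\ ,\\
\|\Psi^*(x)-\Psi^*(y)\|&\asymp&\min\left(d(x,y),\ d(x,y)^{1-1/p}\right)
\end{eqnarray*}
for all $x,y\in X$.
\item For every $n\in\N$ the restrictions of these two actions to $Sp(n,1)$ are
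continuous and proper.
\end{enumerate}
\end{theorem}

\noindent\underline{Remarks:}
\begin{enumerate}
\item Taking $p=16$ we see that the answer to Question \ref{question} is negative.
For this $E$ none of the groups $Sp(n,1)$ has $(F_E)$.
\item The growth exponent $1-\frac1p$ is the largest possible one for a space
with $(C_p)$. Such a space has modulus of smoothness of power type $q$. By
\cite{NP}, Thm.~1.1, the equivariant compression exponent of a finitely generated
non-amenable group in such a space is at most $\frac1q$. This applies to a
cocompact lattice in $Sp(2,1)$.
\item The theorem becomes false if $p_0$ is replaced by $2$, see
Proposition \ref{near2}. We do not claim that $p_0$ is optimal.
\item We do not assert that $E$ is an $L^p$-space, and the theorem does not
determine for which $p$ the group $Sp(n,1)$ has fixed points on $L^p$. It shows
that for $p\ge 16$ a fixed point theorem on $L^p$ cannot be derived only from
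properties shared by all subspaces of strictly $\frac2p$-Hilbertian spaces,
however large $n$ may be.
\end{enumerate}

\subsection{Idea of the proof}

Let $\psi:=\log\cosh d$, and let $\beta_x$ be the differential of $\psi(x,\cdot)$.
The differences $\beta_x-\beta_y$ form a cocycle with values in the bounded
functions on the unit tangent bundle. They are integrals along geodesics of the
mixed second derivative $k$ of $-\psi$, and $k$ decays like $e^{-d}$. The
classical way to obtain a uniformly convex norm is to integrate over $X_n$.
Since the volume grows like $e^{(4n+2)d}$, this requires $p>4n+2$.

We make no use of the volume. Instead we insert $k$ into the holomorphic family
of invariant kernels
$$K_s=(\cosh d)^{1-s}\,k\ ,\qquad K_1=k\ .$$
Two properties of this family do not depend on the dimension. If $\Ree s\ge0$,
then $|K_s|\le1$. If $s$ is {\em real} and $s\ge5$, then $K_s$ is positive
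definite (Proposition \ref{posdef}). So we have a Banach space estimate on the
imaginary axis and a Hilbert space estimate on the half line $[5,\infty)$.
These two sets together form the boundary of the slit half plane
$\{\Ree s>0\}\setminus[5,\infty)$, which contains the point $s=1$. Seen from
this point the slit has harmonic measure
$$\theta_0:=\frac2\pi\arcsin\frac15=\frac2{p_0}\ .$$
Therefore the cocycle takes values in a strictly $\theta$-Hilbertian space for
every $\theta<\theta_0$. We obtain its growth by pairing it with the functionals
given by integration along geodesic segments.

\subsection{Specializations}

\subsubsection{Subgroups of the classical groups of rank one}

The groups $SO(n,1)$ and $SU(n,1)$ are closed subgroups of $Sp(n,1)$. We take
$p=16$ in Theorem \ref{main}.

\begin{kor}
There is a separable, uniformly convex and uniformly smooth Banach space on which
every closed subgroup of each of the groups $SO(n,1)$, $SU(n,1)$, $Sp(n,1)$,
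$n\in\N$, acts continuously and properly by affine isometries.
\end{kor}

This includes the cocompact lattices in $Sp(n,1)$, $n\ge2$, which are hyperbolic
Kazhdan groups of unbounded dimension. The same space carries a proper action of
every discrete group $\Gamma$ which has a homomorphism to $G$ such that
$d(o,\gamma o)\to\infty$ as $\gamma\to\infty$ in $\Gamma$.

\subsubsection{The critical Clarkson exponent}

\begin{ddd}
For $2\le n<\infty$ let $\wp(n)$ be the infimum of those $p\ge2$ for which
$Sp(n,1)$ fails to have $(F_E)$ for some Banach space $E$ satisfying $(C_p)$.
\end{ddd}

The actions on $L^p$-spaces give $\wp(n)\le4n+2$. In the other direction, a limit
argument which goes back to Fisher and Margulis (see \cite{BFGM}) gives the
following. We include the proof in Subsection \ref{pnear2}.

\begin{prop}\label{near2}
There is $p_1>2$ such that $\wp(n)\ge p_1$ for all $n\ge2$.
\end{prop}

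Together with Theorem \ref{main} this determines the order of magnitude of $\wp(n)$.

\begin{kor}
For all $n\ge 2$ we have $2<p_1\le\wp(n)\le p_0<16$.
\end{kor}

The upper bound is smaller than $4n+2$ as soon as $n\ge4$.

\subsubsection{Orbits of almost linear growth}

We now use the action on $E^*$ for large $p$.

\begin{kor}
For every $\alpha<1$ there are a uniformly convex Banach space, an action of $G$
on it by affine isometries, and $c>0$, such that $\|g\cdot0\|\ge c\,d(o,go)^\alpha$
for all $g\in G$ with $d(o,go)\ge1$.
\end{kor}

\subsection{Related results}\label{related}

\subsubsection{Results of P. Pansu and of Y. de Cornulier, R. Tessera and A. Valette}

The closest earlier result is the following. The non-vanishing of the cohomology
is due to Pansu \cite{pansu}, and properness was shown in \cite{CTV}.

\begin{theorem}[Pansu, de Cornulier--Tessera--Valette]
If $p>4n+2$, then $Sp(n,1)$ acts properly by affine isometries on $L^p(Sp(n,1))$.
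\end{theorem}

Yu \cite{yu} constructed a proper action of an arbitrary hyperbolic group on an
$\ell^p$-space, where $p$ depends on the group. Our cocycle $\beta_x-\beta_y$ is of a
familiar kind. It is a smooth variant of the difference of two radial vector
fields used in \cite{CDHL}. For real and complex hyperbolic spaces the kernel
$\log\cosh d$ is conditionally of negative type by Faraut and Harzallah \cite{FH}.
What is new here is the norm in which the cocycle is measured.

\subsubsection{Results of Y. Shalom and S. Nishikawa}

Nishikawa \cite{nishikawa} proved the following theorem, which extends an
unpublished result of Shalom. The growth of such cocycles is studied in \cite{BG}.

\begin{theorem}[Shalom, Nishikawa]
For every $n\in\N$ the group $Sp(n,1)$ has a proper affine action on a Hilbert
space whose linear part is uniformly bounded.
\end{theorem}

By \cite{BFGM}, Prop.~2.3, such an action is isometric for an equivalent
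uniformly convex norm. The modulus of convexity obtained in this way depends on
the bound of the representation, and these papers give no bound which is
independent of $n$. Thus they do not answer Question \ref{question}.

\subsubsection{Results of T. de Laat and M. de la Salle}

For the class of spaces which we use, the analogue of Question \ref{question} for
random hyperbolic groups has a positive answer \cite{dLdlS}.

\begin{theorem}[de Laat--de la Salle]
Let $E$ be a closed subspace of a strictly $\theta$-Hilbertian space. A random
group in the triangular model with $m$ generators and fixed density greater than
$\frac13$ has $(F_E)$ with probability tending to $1$ as $m\to\infty$.
\end{theorem}

A theorem of the same form holds for simple Lie groups whose real rank is large
in terms of $E$ \cite{dLMdlS}. By later work (\cite{oppenheim}, \cite{dLdlS2}),
connected simple Lie groups of rank at least two with finite centre have $(F_E)$
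for all uniformly convex $E$. Theorem \ref{main} shows that in rank one a large
dimension has no such effect.

\subsubsection{Sources of the tools}

Lemma \ref{wallach} is a part of the classical determination of the Wallach set
by Berezin, Gindikin, Rossi--Vergne and Wallach, see \cite{FK}. Interpolation
along holomorphic families of representations goes back to Kunze and Stein
\cite{KS}. The role of harmonic measure is familiar from the interpolation of
families of Banach spaces \cite{CCRSW}. We only need interpolation of couples,
because Lemma \ref{decomp} provides a decomposition of the kind used in the
$J$-method of Lions and Peetre (\cite{BL}, Ch.~3).

\section{Elements of quaternionic hyperbolic geometry}

\subsection{The kernels $K_s$}

We use the following standard facts (see \cite{BH}, Ch.~II.10, and \cite{DSU},
Ch.~2). The distance (\ref{dist}) belongs to the Riemannian metric
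\begin{equation}\label{metric}
|\xi|_x^2=\frac{|\xi|^2}{1-|x|^2}+\frac{|\xi x^*|^2}{(1-|x|^2)^2}\ ,
\qquad x\in X,\ \xi\in\HH^\infty\ .
\end{equation}
The group $G$ acts by diffeomorphisms which preserve this metric. The intersection
of $X$ with a subspace of finite dimension $n$ is a totally geodesic copy of
$X_n$. In particular, any two points are joined by a unique geodesic segment, and
every unit vector is tangent to a geodesic.

Let $Y:=\{(x,\xi)\in X\times\HH^\infty\:|\:|\xi|_x=1\}$ be the unit tangent
bundle, with the topology induced by the norm. By a {\em segment} we mean a
geodesic $\gamma:[0,L]\to X$ of unit speed. Its tangent vectors are denoted by
$\dot\gamma(t)\in Y$.

By (\ref{dist}) the function $\psi(x,y):=\log\cosh d(x,y)$ is smooth on
$X\times X$. We write $\partial_\xi$ for the derivative in the first variable in
direction $\xi$, and $\partial_\eta$ for the derivative in the second variable in
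direction $\eta$.

\begin{ddd}
For $v=(x,\xi)$ and $v'=(y,\eta)$ in $Y$ and $s\in\R$ we define
$$u(v,v'):=\frac1{\cosh d(x,y)}\ ,\qquad
k(v,v'):=-\partial_\xi\partial_\eta\psi(x,y)\ ,\qquad
\kappa:=\frac ku\ ,\qquad K_s:=u^s\kappa\ .$$
\end{ddd}

These kernels on $Y\times Y$ are real, symmetric, continuous and $G$-invariant,
and we have $K_1=k$.

In order to compute them on a finite subset of $Y$ we choose an orthonormal basis
of the quaternionic span of all the vectors which occur. So we may work in $\HH^n$
with $n<\infty$. Let $\iota:\HH\to M_2(\C)$ be the standard embedding of real
$*$-algebras. It satisfies $\det\iota(a)=|a|^2$ and $\tr\iota(a)=2\Ree a$.
Applying $\iota$ to each entry we turn $x\in\HH^n$ into a complex $2\times2n$
matrix $\iota(x)$ of operator norm $|x|$, and $\iota(x)\iota(y)^*=\iota(xy^*)$.

\begin{lem}\label{formula}
Put $z:=\iota(x)$ and $w:=\iota(y)$. Then
\begin{equation}\label{kform}
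k(v,v')=\frac12\tr\left[(1-zw^*)^{-1}\,\iota(\xi)\,(1-w^*z)^{-1}\,\iota(\eta)^*\right]\ .
\end{equation}
Moreover, $|\kappa(v,v')|\le1$ and $\kappa(v,v)=1$ for all $v,v'\in Y$.
\end{lem}

\begin{proof}
Up to summands which depend only on $x$ or only on $y$, the function $\psi$ is
equal to $\frac12\log\det(1-zw^*)$. Let $A:=(1-zw^*)^{-1}$. Then
$$-\partial_\xi\log\det(1-zw^*)=\tr\left[A\,\iota(\xi)\,w^*\right]\ ,\qquad
\partial_\eta A=A\,z\,\iota(\eta)^*A\ .$$
Hence $2k=\tr[A\,\iota(\xi)\,(1+w^*Az)\,\iota(\eta)^*]$. Since
$1+w^*Az=(1-w^*z)^{-1}$, this is (\ref{kform}).

For the remaining assertions we can assume by invariance that $x=o$. Then
$|\xi|=1$, and (\ref{kform}) gives $k(v,v')=\Ree(\xi\eta^*)$. By (\ref{metric})
and (\ref{dist}) we have $|\eta|\le\sqrt{1-|y|^2}=u(v,v')$. Thus $|k|\le u$. If
$v'=v$, then $k=u=1$.
\end{proof}

\begin{lem}\label{line}
For $s>0$ there is $C_s<\infty$ such that for all segments $\gamma:[0,L]\to X$
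and all $v\in Y$
$$\int_0^L u(\dot\gamma(t),v)^s\,dt\le C_s\min(L,1)\ .$$
\end{lem}

\begin{proof}
The integral is at most $L$. Let $y$ be the base point of $v$, and let
$\gamma(t_0)$ be a point of the segment closest to $y$. The triangle inequality
gives $|t-t_0|\le2\,d(\gamma(t),y)$. So the integrand is at most
$2^se^{-s|t-t_0|/2}$, and the integral is at most $2^{s+2}/s$.
\end{proof}

\subsection{Positive definiteness}

Let $K$ be a kernel on a set, and let $\alpha=(\alpha_i,v_i)_i$ be a finite system
of complex numbers and points. We write
$$K[\alpha]:=\sum_{i,j}\alpha_i\bar\alpha_jK(v_i,v_j)\ .$$
The kernel is called positive definite if $K[\alpha]\ge0$ for all $\alpha$. By
Schur's theorem a product of positive definite kernels is positive definite.

Let $D_{m,N}$ be the set of complex $m\times N$ matrices of operator norm less
than one. For $z,w\in D_{m,N}$ and $\nu\in\R$ we set
$$\Delta(z,w)^{-\nu}:=\prod_{i=1}^m(1-\lambda_i)^{-\nu}\ ,$$
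where $\lambda_1,\dots,\lambda_m$ are the eigenvalues of $zw^*$ and the powers are
principal values. This is the continuous branch of $\det(1-zw^*)^{-\nu}$ which is
equal to $1$ at $z=w=0$. We recall the proof of the following known fact.

\begin{lem}\label{wallach}
If $\nu=1$ or $\nu\ge m-1$, then $\Delta^{-\nu}$ is positive definite on $D_{m,N}$
for every $N$.
\end{lem}

\begin{proof}
The Cauchy identity and the hook content formula (\cite{macdonald}, I.3, I.4)
give the Taylor expansion
$$\prod_{i=1}^m(1-\lambda_i)^{-\nu}=\sum_{\mathbf m}c_{\mathbf m}(\nu)\,
s_{\mathbf m}(\lambda_1,\dots,\lambda_m)\ ,\qquad
c_{\mathbf m}(\nu)=\prod_{(i,j)\in\mathbf m}\frac{\nu+j-i}{h(i,j)}\ .$$
Here $\mathbf m$ runs over the partitions with at most $m$ rows, ordered by size,
$s_{\mathbf m}$ is the Schur polynomial, and $h(i,j)>0$ is the hook length. (The
identity holds first for $\nu\in\N$, and then for all $\nu$, since the Taylor
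coefficients are polynomials in $\nu$.) If $\nu\ge m-1$, then all factors of
$c_{\mathbf m}(\nu)$ are non-negative. If $\nu=1$, then $c_{\mathbf m}(\nu)$ is $1$
for partitions with at most one row and $0$ otherwise. Finally, if
$S_{\mathbf m}$ denotes the Schur functor, then
$s_{\mathbf m}(\lambda_1,\dots,\lambda_m)=\tr[S_{\mathbf m}(z)S_{\mathbf m}(w)^*]$,
and this kernel is positive definite.
\end{proof}

The condition on $\nu$ does not involve $N$. This is the reason why our results
do not depend on the dimension.

\begin{prop}\label{posdef}
If $s\ge5$, then $K_s$ is positive definite on $Y$.
\end{prop}

\begin{proof}
We shall twice use the following remark. Let $I$ be a finite set, and assume that
a kernel on $I\times\{t\in\C\:|\:|t|<\epsilon\}$ is positive definite and given by
a convergent series $\sum_{l\ge0}P_l(i,i')\,(t\bar t')^l$. Then $P_1$ is positive
definite on $I$. To see this, put $t=\frac\epsilon2e^{\mathrm i\phi}$,
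$t'=\frac\epsilon2e^{\mathrm i\phi'}$, and integrate against
$e^{-\mathrm i\phi}e^{\mathrm i\phi'}d\phi\,d\phi'$.

Let $\nu:=\frac{s-1}2\ge2$ and $N:=2n$. We consider $z,w\in D_{2,N}$, columns
$a,a'\in\C^2$, rows $b,b'\in\C^N$, and small $t,t'\in\C$.

First we append the columns $ta$ and $t'a'$ to $z$ and $w$. This gives elements
of $D_{2,N+1}$, and
$$\det(1-zw^*-t\bar t'\,aa'^*)=\det(1-zw^*)\left(1-t\bar t'\,a'^*(1-zw^*)^{-1}a\right)\ .$$
We apply Lemma \ref{wallach} with $m=2$ and the exponent $\nu-1\ge1$. By the
remark, the kernel
\begin{equation}\label{col}
((z,a),(w,a'))\mapsto\Delta(z,w)^{-(\nu-1)}\ a'^*(1-zw^*)^{-1}a
\end{equation}
is positive definite.

Next we append the rows $tb$ and $t'b'$ to $z$ and $w$. This gives elements $Z,W$
of $D_{3,N}$ with
$$\det(1-ZW^*)=\det(1-w^*z-t\bar t'\,b'^*b)
=\det(1-zw^*)\left(1-t\bar t'\,b(1-w^*z)^{-1}b'^*\right)\ .$$
We apply Lemma \ref{wallach} with $m=3$ and the exponent $1$. By the remark, the
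kernel
\begin{equation}\label{row}
((z,b),(w,b'))\mapsto\Delta(z,w)^{-1}\ b(1-w^*z)^{-1}b'^*
\end{equation}
is positive definite.

The product of (\ref{col}) and (\ref{row}) is the value of
\begin{equation}\label{prod}
((z,M),(w,M'))\mapsto\Delta(z,w)^{-\nu}\ \tr\left[(1-zw^*)^{-1}M(1-w^*z)^{-1}M'^*\right]
\end{equation}
at $M=ab$, $M'=a'b'$. The expression (\ref{prod}) is additive in $M$ and in $M'$,
and every $2\times N$ matrix is a sum of two matrices of the form $ab$. Hence
(\ref{prod}) is positive definite on the set of all pairs $(z,M)$.

Now let $z=\iota(x)$ and $w=\iota(y)$. The eigenvalues of $\iota(xy^*)$ are complex
conjugate, so that $\Delta(z,w)^{-\nu}=|1-xy^*|^{-2\nu}$. By (\ref{dist}) and
(\ref{kform}), the number $K_s(v,v')=u(v,v')^{2\nu}k(v,v')$ is the product of
$\frac12(1-|x|^2)^\nu(1-|y|^2)^\nu$ with the value of (\ref{prod}) at
$M=\iota(\xi)$, $M'=\iota(\eta)$. The proposition follows.
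\end{proof}

\section{Functional analytic preparations}

\subsection{Complex interpolation}\label{interp}

Let $B$ be a Banach space, and let $\cH\subset B$ be a Hilbert space with
$\|f\|_B\le\|f\|_\cH$. Let $\theta\in(0,1)$ and $F:=[B,\cH]_\theta$. We use the
following properties of the complex method (\cite{BL}, Ch.~4 and Thm.~5.1.2).
\begin{itemize}
\item[(I1)] $F$ is a Banach space, the inclusions $\cH\subset F\subset B$ are
continuous, and $\|f\|_F\le\|f\|_B^{1-\theta}\|f\|_\cH^\theta$ for $f\in\cH$.
\item[(I2)] If a linear map between two couples has norms at most $M_0$ and $M_1$
at the end points, then its norm between the interpolation spaces is at most
$M_0^{1-\theta}M_1^\theta$.
\item[(I3)] Let $\ell^r_2(B)$ denote $B\oplus B$ with the $\ell^r$-norm. Then
$[\ell_2^{r_0}(B),\ell_2^2(\cH)]_\theta=\ell_2^r(F)$ isometrically, where
$r_0\in[1,\infty]$ and $\frac1r=\frac{1-\theta}{r_0}+\frac\theta2$.
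\end{itemize}

\begin{lem}\label{clarkson}
The space $F$ satisfies $(C_p)$ for $p=2/\theta$. If a Banach space satisfies
$(C_p)$, then so do its closed subspaces and its dual.
\end{lem}

\begin{proof}
Let $T(f,h):=(f+h,f-h)$. A space $E$ satisfies $(C_p)$ if and only if
$T:\ell_2^q(E)\to\ell_2^p(E)$ has norm at most $2^{1/p}$. The norm of
$T:\ell^1_2(B)\to\ell^\infty_2(B)$ is at most $1$, and the norm of
$T:\ell^2_2(\cH)\to\ell^2_2(\cH)$ is at most $\sqrt2$. So the first assertion
follows from (I2) and (I3). The assertion about subspaces is clear. The adjoint of
$T:\ell_2^q(E)\to\ell_2^p(E)$ is $T:\ell_2^q(E^*)\to\ell_2^p(E^*)$, which gives
the assertion about the dual.
\end{proof}

\subsection{Reproducing kernels}\label{rk}

Let $K$ be a continuous real positive definite kernel on $Y$ with $K(v,v)=1$ for
all $v$. Its reproducing kernel Hilbert space $\cH_K$ (see \cite{aronszajn})
consists of those functions $f:Y\to\C$ for which there is $M\ge0$ with
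\begin{equation}\label{rkhs}
\Big|\sum_i\alpha_if(v_i)\Big|\le M\,K[\alpha]^{1/2}
\end{equation}
for all finite systems $\alpha=(\alpha_i,v_i)_i$. The norm of $f$ is the smallest
such $M$. Systems with one and two points give
$$|f(v)|\le\|f\|_{\cH_K}\ ,\qquad |f(v)-f(v')|^2\le\|f\|^2_{\cH_K}\,(2-2K(v,v'))\ .$$
Thus $\cH_K$ is contractively included in the space $C_b(Y)$ of bounded continuous
functions with the supremum norm.

For a segment $\gamma:[0,L]\to X$ and $f\in C_b(Y)$ we define
$$I_\gamma(f):=\int_0^Lf(\dot\gamma(t))\,dt\ ,\qquad
K[\gamma]:=\int_0^L\!\!\int_0^LK(\dot\gamma(t),\dot\gamma(t'))\,dt\,dt'\ .$$

\begin{lem}\label{cs}
For all $f\in\cH_K$ and all finite systems $\alpha$ we have
$$|I_\gamma(f)|\le\|f\|_{\cH_K}\,K[\gamma]^{1/2}\ ,\qquad
\Big|\sum_i\alpha_i\int_0^LK(\dot\gamma(t),v_i)\,dt\Big|\le K[\gamma]^{1/2}K[\alpha]^{1/2}\ .$$
\end{lem}

\begin{proof}
Replace the integrals by Riemann sums. Then the first inequality is (\ref{rkhs}),
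and the second is the Cauchy--Schwarz inequality for the semidefinite form defined
by $K$. All integrands are continuous, so we can pass to the limit.
\end{proof}

\subsection{A decomposition of the first power}

In this subsection $u$ is a variable in $(0,1]$. We write the function $u$ as a sum
of pieces, each of which is a superposition of powers $u^s$ with real $s\ge5$.

Fix $\tau\in(0,\theta_0)$, so that $0<\sin(\pi\tau/2)<\frac15$. We define
$$\sigma:=\frac{1-5\sin(\pi\tau/2)}{1-\sin(\pi\tau/2)}\in(0,1)\ ,\qquad
S(\zeta):=\sigma+(5-\sigma)\sin\frac{\pi\zeta}2\ .$$
The entire function $S$ satisfies $S(\tau)=1$. For $a\in[0,1]$ and $r\in\R$ we have
\begin{eqnarray}
\Ree S(a+\mathrm ir)&=&\sigma+(5-\sigma)\sin\frac{\pi a}2\cosh\frac{\pi r}2\ \ge\ \sigma\ ,\label{s0}\\
s_r\ :=\ S(1+\mathrm ir)&=&\sigma+(5-\sigma)\cosh\frac{\pi r}2\ \in\ [5,\infty)\ .\label{s1}
\end{eqnarray}
Let $\mu$ be the probability measure $\pi^{-1/2}e^{-r^2}dr$ on $\R$.

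\begin{lem}\label{decomp}
There are continuous functions $c_j:\R\to\C$, $j\in\Z$, such that the functions
$$\Phi_j(u):=\int_\R c_j(r)\,u^{s_r}\,d\mu(r)$$
have the following properties for all $u\in(0,1]$.
\begin{enumerate}
\item $\sup_r|c_j(r)|\le3e^{j(1-\tau)}$, and hence $|\Phi_j(u)|\le3e^{j(1-\tau)}u^5$.
\item $|\Phi_j(u)|\le e^{-j\tau}u^\sigma$.
\item $\sum_{j\in\Z}\Phi_j(u)=u$, and the series converges uniformly.
\end{enumerate}
\end{lem}

\begin{proof}
For $\lambda\in\R$ and $a\in[0,1]$ consider
$$\phi_\lambda(u):=\frac1{2\pi}\int_\R e^{(\zeta-\tau)^2+\lambda(\zeta-\tau)}\,u^{S(\zeta)}\,dr\ ,
\qquad\zeta=a+\mathrm ir\ .$$
By (\ref{s0}) the modulus of the integrand is at most
$e^{1-r^2}e^{\lambda(a-\tau)}u^\sigma$. So the integral converges, and by Cauchy's
theorem it does not depend on $a$. We evaluate it for three values of $a$, using
that $\frac{e\sqrt\pi}{2\pi}<1$.

For $a=0$ we get $|\phi_\lambda(u)|\le e^{-\lambda\tau}u^\sigma$.

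For $a=1$ we get $\phi_\lambda(u)=\int_\R \tilde c_\lambda(r)u^{s_r}d\mu(r)$, where
$\tilde c_\lambda(r)$ is continuous in $(\lambda,r)$, does not depend on $u$, and satisfies
$|\tilde c_\lambda(r)|\le e^{\lambda(1-\tau)}$. These two estimates show that
$\lambda\mapsto\phi_\lambda(u)$ is integrable over $\R$.

For $a=\tau$ we get
$$\phi_\lambda(u)=\frac1{2\pi}\int_\R e^{-r^2}u^{S(\tau+\mathrm ir)}\,e^{\mathrm i\lambda r}\,dr\ .$$
Fourier inversion at $r=0$ now gives $\int_\R\phi_\lambda(u)\,d\lambda=u^{S(\tau)}=u$.

We put $c_j:=\int_j^{j+1}\tilde c_\lambda\,d\lambda$, so that
$\Phi_j=\int_j^{j+1}\phi_\lambda\,d\lambda$. Then 1, 2 and the formula in 3 follow.
The convergence is uniform by 1 for $j<0$ and by 2 for $j\ge0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{The interpolation space}

Let $p>p_0$ and $\theta:=2/p$. Then $\theta<\theta_0$, and we put
$\tau:=\frac12(\theta+\theta_0)$. We use the objects $\sigma$, $s_r$, $\mu$, $c_j$,
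$\Phi_j$ associated with this $\tau$. The letter $C$ denotes constants which depend
only on $p$.

\begin{ddd}
We define
$$\bar K:=\int_\R K_{s_r}\,d\mu(r)\ ,\qquad B:=C_b(Y)\ ,\qquad\cH:=\cH_{\bar K}\ ,
\qquad F:=[B,\cH]_\theta\ .$$
\end{ddd}

By (\ref{s1}), Proposition \ref{posdef} and Lemma \ref{formula}, the kernel
$\bar K$ is positive definite and equal to $1$ on the diagonal. It is continuous by
dominated convergence. Hence Subsections \ref{rk} and \ref{interp} apply.

For $g\in G$ let $\varrho(g)f:=f\circ g^{-1}$. This defines a representation of $G$ by
isometries of $B$. Since $\bar K$ is $G$-invariant, (\ref{rkhs}) shows that
$\varrho(g)$ restricts to an isometry of $\cH$. Applying (I2) to $\varrho(g)$ and
$\varrho(g^{-1})$ we see that $G$ acts on $F$ by linear isometries.

Let $\gamma:[0,L]\to X$ be a segment, and put $\ell:=\min(L,1)$. For $s\ge5$ we have
$|K_s|\le u^5$. So Lemma \ref{line} gives
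\begin{equation}\label{energy}
K_s[\gamma]\le CL\ell\quad\mbox{for all $s\ge5$}\ ,\qquad\bar K[\gamma]\le CL\ell\ .
\end{equation}

\begin{lem}\label{functional}
We have $\|I_\gamma\|_{F^*}\le C\min(L,L^{1-1/p})$.
\end{lem}

\begin{proof}
The norm of $I_\gamma$ on $B$ is at most $L$. By Lemma \ref{cs} and (\ref{energy})
its norm on $\cH$ is at most $C(L\ell)^{1/2}$. By (I2) its norm on $F$ is at most
$$CL^{1-\theta}(L\ell)^{\theta/2}=CL^{1-1/p}\ell^{1/p}=C\min(L,L^{1-1/p})\ .$$
\end{proof}

\subsection{The norm of the cocycle}

\begin{ddd}
For $x\in X$ we define $\beta_x:Y\to\R$ by $\beta_x(y,\eta):=\partial_\eta\psi(x,y)$.
\end{ddd}

The function $\psi(x,\cdot)$ is smooth and $1$-Lipschitz for $d$. Therefore
$\beta_x\in B$. The invariance of $\psi$ gives $\varrho(g)\beta_x=\beta_{gx}$. If
$\gamma:[0,L]\to X$ is the segment from $x$ to $x'$, then by the fundamental theorem
of calculus
\begin{eqnarray}
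\beta_x(v)-\beta_{x'}(v)&=&\int_0^Lk(\dot\gamma(t),v)\,dt\ ,\qquad v\in Y\ ,\label{ftc1}\\
I_\gamma(\beta_y)&=&\psi(y,x')-\psi(y,x)\ ,\qquad y\in X\ .\label{ftc2}
\end{eqnarray}

The next proposition is the main step of the proof.

\begin{prop}\label{cocycle}
Let $x,x'\in X$ and $L:=d(x,x')$. Then $\beta_x-\beta_{x'}\in F$, and
$$\|\beta_x-\beta_{x'}\|_F\le C\min(L,L^{1/p})\ .$$
\end{prop}

\begin{proof}
Let $\gamma$ be the segment from $x$ to $x'$. For $j\in\Z$ and $v\in Y$ we put
$$f_j(v):=\int_0^L\Phi_j\big(u(\dot\gamma(t),v)\big)\,\kappa(\dot\gamma(t),v)\,dt\ .$$
Since $k=u\kappa$ and $|\kappa|\le1$, Lemma \ref{decomp}, 3, and (\ref{ftc1}) show that
\begin{equation}\label{series}
\beta_x-\beta_{x'}=\sum_{j\in\Z}f_j
\end{equation}
pointwise on $Y$.

We first estimate the supremum norm. Lemma \ref{decomp}, 1 and 2, and
Lemma \ref{line} give
\begin{equation}\label{sup}
\sup_Y|f_j|\le C\,\ell\,\min\left(e^{-j\tau},e^{j(1-\tau)}\right)\ .
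\end{equation}

Next we estimate the Hilbert norm. By the definition of $\Phi_j$ and Fubini's theorem,
$$f_j(v)=\int_\R c_j(r)\int_0^LK_{s_r}(\dot\gamma(t),v)\,dt\,d\mu(r)\ .$$
Let $\alpha=(\alpha_i,v_i)_i$ be a finite system. We apply Lemma \ref{cs} to each
of the positive definite kernels $K_{s_r}$. Then we use Lemma \ref{decomp}, 1, the
bound (\ref{energy}), and the Cauchy--Schwarz inequality for $\mu$. We obtain
\begin{eqnarray*}
\Big|\sum_i\alpha_if_j(v_i)\Big|
&\le&\int_\R|c_j(r)|\,K_{s_r}[\gamma]^{1/2}\,K_{s_r}[\alpha]^{1/2}\,d\mu(r)\\
&\le&Ce^{j(1-\tau)}(L\ell)^{1/2}\,\bar K[\alpha]^{1/2}\ .
\end{eqnarray*}
By (\ref{rkhs}) this means that $f_j\in\cH$ and
\begin{equation}\label{hilb}
\|f_j\|_\cH\le Ce^{j(1-\tau)}(L\ell)^{1/2}\ .
\end{equation}

We combine (\ref{sup}) and (\ref{hilb}) by means of (I1). Note that
$\ell^{1-\theta}(L\ell)^{\theta/2}=\min(L,L^{1/p})$ and
$-\tau(1-\theta)+(1-\tau)\theta=\theta-\tau$. Thus
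$$\|f_j\|_F\le C\min(L,L^{1/p})\cdot
\begin{cases}e^{-j(\tau-\theta)}&\mbox{if $j\ge0$}\ ,\\ e^{j(1-\tau)}&\mbox{if $j<0$}\ .\end{cases}$$
Since $\theta<\tau<1$, the series $\sum_jf_j$ converges absolutely in $F$, and the
norm of its sum is at most $C\min(L,L^{1/p})$. Convergence in $F$ implies pointwise
convergence. So by (\ref{series}) the sum is $\beta_x-\beta_{x'}$.
\end{proof}

\subsection{Construction of the actions}

\begin{ddd}
Let $E\subset F$ be the closed linear span of the functions $\beta_x-\beta_{x'}$,
$x,x'\in X$. For $x,x'\in X$ let $J(x,x')\in E^*$ be the restriction of $I_\gamma$ to
$E$, where $\gamma$ is the segment from $x$ to $x'$. We put
$$\Psi(x):=\beta_x-\beta_o\ ,\qquad\Psi^*(x):=J(o,x)\ .$$
\end{ddd}

By Proposition \ref{cocycle} the map $\Psi$ is Lipschitz. Since $X$ is separable,
so is $E$. Together with Lemma \ref{clarkson} this proves assertion 1 of the theorem.

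The subspace $E$ is invariant under $\varrho$. Let $\varrho^*$ be the contragredient
representation on $E^*$. Then $\varrho^*(g)J(x,x')=J(gx,gx')$. By (\ref{ftc2}) the identity
$$J(x,x')+J(x',x'')=J(x,x'')$$
holds on every function $\beta_y-\beta_{y'}$, and hence on $E$. It follows that
$$g\cdot f:=\varrho(g)f+\Psi(go)\ ,\qquad g\cdot\omega:=\varrho^*(g)\omega+\Psi^*(go)$$
are actions of $G$ by affine isometries on $E$ and on $E^*$, and that $\Psi$ and
$\Psi^*$ are equivariant.

Let $L=d(x,x')>0$. We have $\Psi(x)-\Psi(x')=\beta_x-\beta_{x'}$ and
$\Psi^*(x')-\Psi^*(x)=J(x,x')$. So Proposition \ref{cocycle} and
Lemma \ref{functional} give the upper bounds in assertion 2. On the other hand,
(\ref{ftc2}) gives
$$\|J(x,x')\|_{E^*}\,\|\beta_x-\beta_{x'}\|_E\ \ge\ I_\gamma(\beta_x-\beta_{x'})
\ =\ 2\log\cosh L\ \ge\ C^{-1}\min(L^2,L)\ .$$
Since $\min(L^2,L)=\min(L,L^{1/p})\min(L,L^{1-1/p})$, the upper bound for either
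factor on the left implies the required lower bound for the other. This proves
assertion 2.

It remains to prove assertion 3. The linear span of $\Psi(X)$ is dense in $E$ by
definition. We claim that the linear span of $\Psi^*(X)$ is dense in $E^*$. The space
$E$ is uniformly convex and therefore reflexive. So it suffices to show that $f=0$ if
$f\in E$ is annihilated by all $J(x,x')$. Such an $f$ is a continuous function on $Y$
whose integral along every segment vanishes. Shrinking the segments we get $f=0$.

Let now $g_i\to g$ in $Sp(n,1)$. Then $g_ix\to gx$ for all $x\in X$. Since $\Psi$ is
continuous and equivariant, $g_i\cdot f\to g\cdot f$ for all $f\in\Psi(X)$. The maps
are affine and $0\in\Psi(X)$, so the same holds on the linear span of $\Psi(X)$. They
are isometries, so it holds on all of $E$, and the action is jointly continuous. The
same argument applies to $E^*$. Finally, $g\mapsto d(o,go)$ is a proper function on
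$Sp(n,1)$. Since $g\cdot0$ is equal to $\Psi(go)$, respectively to $\Psi^*(go)$, both
actions are proper by assertion 2. This finishes the proof of Theorem \ref{main}.
\hfill$\Box$

\subsection{Proof of Proposition \ref{near2}}\label{pnear2}

We use the standard rescaling argument (compare \cite{shalom}, Sec.~6). Let $\Gamma$ be
a cocompact lattice in $Sp(2,1)$, and let $\Sigma$ be a finite generating set. The group
$\Gamma$ has property (T), so its isometric actions on Hilbert spaces have fixed points
\cite{BHV}. We claim that there is $p_1>2$ such that $\Gamma$ has $(F_E)$ whenever $E$
satisfies $(C_p)$ for some $p\in[2,p_1)$.

If not, then $\Gamma$ acts without fixed point on spaces $E_i$ satisfying $(C_{p^{(i)}})$,
where $p^{(i)}\to2$. Put $\delta(f):=\max_{g\in\Sigma}\|g\cdot f-f\|>0$. There is a point
$f_i\in E_i$ such that $\delta\ge\frac12\delta(f_i)$ on the ball of radius $i\,\delta(f_i)$
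around $f_i$. Indeed, otherwise we could construct a Cauchy sequence along which $\delta$ is
at least halved at each step, and its limit would be a fixed point. After conjugating the
action by a translation and a dilation we can assume that $f_i=0$ and $\delta(f_i)=1$. Then
$\Gamma$ acts by affine isometries on a non-principal ultraproduct of the $E_i$, and
$\delta\ge\frac12$ everywhere on this space. The ultraproduct satisfies $(C_2)$. Applying
$(C_2)$ to the pairs $(f,h)$ and $(f+h,f-h)$ we obtain the parallelogram law. So the
ultraproduct is a Hilbert space, and this contradiction proves the claim.

Let now $Sp(n,1)$, $n\ge2$, act continuously by affine isometries on a space with $(C_p)$,
where $p<p_1$. By the claim $\Gamma$ has a fixed point. Since $\Gamma$ is cocompact, the
orbits of $Sp(2,1)$ are bounded. By the Cartan decomposition $Sp(n,1)=U\,Sp(2,1)\,U$, where
$U=Sp(n)\times Sp(1)$ is compact. So the orbits of $Sp(n,1)$ are bounded. In a uniformly
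convex space a bounded orbit has a unique circumcentre, and this point is fixed.
\hfill$\Box$

\end{document}
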